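\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb}
\newcommand\R{\mathbb R}\newcommand\T{\mathbb T}\newcommand\X{\mathbb X}
\newcommand\cH{\mathcal H}\newcommand\cN{\mathcal N}\newcommand\cV{\mathcal V}
\newcommand\cA{\mathcal A}\newcommand\cB{\mathcal B}\newcommand\cQ{\mathcal Q}
\newcommand\cT{\mathcal T}\newcommand\cF{\mathcal F}\newcommand\cR{\mathcal R}
\newcommand\eps{\varepsilon}\newcommand\la{\langle}\newcommand\ra{\rangle}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Polynomial growth of Sobolev norms]{Smooth solutions with polynomially growing Sobolev norms for the cubic Schr\"odinger equation with a perturbed harmonic potential in dimension $d=3$}
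\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the defocusing cubic Schr\"odinger equation on $\R^3$ with the time-independent potential $|x|^2+\kappa W(x)$. Here $W$ ranges over an explicit open set of radial Schwartz functions, which contains all narrow Gaussian wells. For every small $\kappa>0$ we construct a Schwartz solution of small energy such that
\[
\|u(t)\|_{\cH^s}=(c_s+o(1))\,t^{\frac23(s-1)},\qquad t\to+\infty,
\]
with $c_s>0$, for all $s>1$ at once. The solution is a standing wave plus a bubble. The bubble gives all its mass to the standing wave and carries a fixed amount of energy to infinite frequency. The proof combines a nondegenerate solitary wave of a continuous resonant equation, an adiabatic expansion to all orders, and a modified energy built from the monodromy of the linearized flow.
\end{abstract}

\maketitle

\noindent{\small\textbf{Key Words:} Schr\"odinger equation, harmonic oscillator, growth of Sobolev norms, energy cascade, continuous resonant equation.}

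\section{Introduction}

This paper concerns the long-time behaviour of
\begin{equation}\label{NLS}
i\partial_tu-Hu-\kappa W(x)u=|u|^2u,\qquad (t,x)\in\R\times\R^3,
\end{equation}
where $H=-\Delta+|x|^2$, $W$ is a real radial Schwartz function and $\kappa>0$ is small. Regularity is measured by $\|u\|_{\cH^s}=\|H^{s/2}u\|_{L^2}$. The equation is globally well posed in $\cH^1$ and preserves $\cH^l$ for every integer $l\ge1$; see \cite{Ca}. Mass and energy bound the $\cH^1$ norm. Growth of a higher norm therefore means that energy moves to high modes. Bourgain \cite{B00} asked, for the equation on the torus, whether such growth can be unbounded and how fast it can be.

Polynomial upper bounds go back to Bourgain \cite{B96} and Staffilani \cite{St}. For the harmonic potential, Planchon--Tzvetkov--Visciglia \cite{PTV} obtained the bound $t^{\frac23(s-1)+}$ in dimension two. Song--Zhang--Zheng \cite{SZZ} recovered it by the upside-down $I$-method and obtained $t^{(s-1)+}$ in dimension three.

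Much less is known about lower bounds. On $\T^2$, Colliander--Keel--Staffilani--Takaoka--Tao \cite{CKSTT} and Guardia--Kaloshin \cite{GK} produced large but finite growth. Hani--Pausader--Tzvetkov--Visciglia \cite{HPTV} found unbounded orbits on $\R\times\T^2$. Very recently Chen \cite{Ch1} constructed, for each $s>1$, a solution in $H^s(\T^2)$ whose $H^s$ norm tends to infinity. The datum depends on $s$, and the rates obtained are slower than any power of $t$. Faster growth is known for equations of Szeg\H o type and related resonant systems \cite{Xu,BG}, and for solutions of limited regularity of the half-wave equation \cite{Ch2}. For the harmonic oscillator, Faou--Rapha\"el \cite{FR} in the linear case and Chabert \cite{Cha} in the cubic case obtained logarithmic growth. They add a \emph{time-dependent} potential, which supplies energy and is designed together with the solution.

We know of no earlier smooth solution with power-law growth for a defocusing Schr\"odinger equation with a time-independent confining potential.

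\subsection{Main Results}
Let $e_n$, $n\ge0$, be the radial eigenfunctions of $H$, with $He_n=(4n+3)e_n$, $\|e_n\|_{L^2}=1$ and $e_n(0)>0$.

\begin{definition}
A real radial Schwartz function $W$ is \emph{admissible} if
\[
q^2:=-\frac{\int We_0^2}{\int e_0^4}>0\qquad\text{and}\qquad \sup_{n\ge1}\ \sqrt n\int(W+2q^2e_0^2)\,e_n^2\,dx<0 .
\]
\end{definition}

\begin{theorem}\label{main}
Let $W$ be admissible. There is $\kappa_0>0$ such that, for every $0<\kappa<\kappa_0$, equation \eqref{NLS} has a radial solution $u\in C^\infty(\R,\mathcal S(\R^3))$ with the following properties.
\begin{enumerate}
\item For every $s>1$ there is $c_s>0$ such that
\[
\lim_{t\to+\infty}t^{-\frac23(s-1)}\|u(t)\|_{\cH^s}=c_s .
\]
\item There is a standing wave $e^{-3it}Q_\kappa$ of \eqref{NLS} such that, as $t\to+\infty$, $\|u(t)-e^{-3it}Q_\kappa\|_{\cH^s}$ tends to zero for $s<1$ and to a positive limit for $s=1$.
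\item $\sup_t\|u(t)\|_{\cH^1}\le C(W)\sqrt\kappa$.
\end{enumerate}
\end{theorem}

\begin{proposition}\label{wells}
The admissible potentials form an open subset of the real radial Schwartz functions. If $w\ge0$ is such a function and $w(0)>0$, then $W(x)=-w(x/a)$ is admissible for all small $a>0$.
\end{proposition}

\begin{remark}
By \textup{(2)}, the orbit is not relatively compact in the energy space. By \textup{(1)}, no subpolynomial improvement of the three-dimensional bound of \cite{SZZ} can be stable under small, smooth, compactly supported, time-independent changes of the potential, even for Schwartz data of small energy.
\end{remark}

\begin{remark}
The potential $W=0$ is not admissible, and we do not treat the unperturbed equation. The well is needed to cancel the positive interaction energy of the bubble. We do not know whether $\frac23(s-1)$ is the largest possible exponent.
\end{remark}

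\subsection{Outline of the proof}
The well lowers the bottom of the spectrum and the nonlinearity raises it. This produces a standing wave $Q$ of frequency exactly $3$, in resonance with the oscillator. We add a bubble $G$ made of modes $e_n$ with $n\sim N$, with fixed energy and with mass of order $N^{-1}$. It focuses at the origin once in each period.

Averaged over a period, the interaction energy has three main terms. The effective potential $W+2Q^2$ gives a negative term of order $N^{-3/2}$. The self-interaction of $G$ gives a positive term of the same order. The coupling $Q|G|^2G$ gives a term of order $N^{-7/4}$. For a particular profile and energy of $G$, the first two cancel to leading order at every scale. The phase of $G$ then stays locked to that of $Q$, and the third term drains the mass of $G$:
\[
\tfrac{d}{dt}N^{-1}\approx-cN^{-7/4},\qquad N\approx c't^{4/3},\qquad \|G\|_{\cH^s}\simeq N^{\frac{s-1}2}.
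\]
Cascades accompanied by condensation on a low mode occur in the explicit solutions of \cite{Xu,BG}, and those of \cite{Xu} underlie \cite{Ch2}. No explicit solution is available here, and there are three difficulties.

First, the profile solves a continuous resonant equation in the sense of \cite{FGH,BGHS}, with an extra linear term, and we need it to be nondegenerate. As in work on sharp Strichartz inequalities \cite{Fo,HZ,Go}, we regard the quartic functional as a quadratic form in $f\otimes f$. Nondegeneracy then follows from a spectral gap of the kind found in Kac's model \cite{CCL}.

Second, the motion must be approximated to all orders. We do this by an iteration in symbol classes with complex modulation parameters. The conservation laws force these parameters to be real.

Third, the linearized flow must grow at most polynomially. The linearized energy oscillates too much for this purpose. We use instead the symplectic product of a solution with its translate by one period. With this bound we solve the equation backwards from $t=+\infty$, following an idea of Merle \cite{Me} and Bourgain--Wang \cite{BW}. For concentration driven by the interaction of two bubbles in a focusing equation, see Jendrej \cite{Je}.

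\smallskip
\noindent\textbf{Organization of this paper.} Section 2 contains estimates for Hermite functions and the proof of Proposition \ref{wells}. The profile is constructed in Section 3 and the approximate solution in Section 4. In Section 5 we bound the linearized flow and prove Theorem \ref{main}.

\subsection{Notations}
All functions on $\R^3$ are radial, and $f_n=\la f,e_n\ra$. We write $\la f,g\ra=\int f\bar g$ and $(f,g)=\Re\la f,g\ra$. The circle $\T=\R/2\pi\mathbb Z$ carries its normalized measure. We set
\[
\cN=\tfrac14(H-3),\qquad S(t)=e^{-it\cN},\qquad \omega_n=n+\tfrac34,\qquad \varpi(x)=1+|x|^{-1},
\]
so that $\cN e_n=ne_n$. The exponent $m+$ stands for every number larger than $m$, and $-\infty$ for every negative number.

\section{Preliminaries}

\subsection{Radial Hermite functions}

\begin{lemma}\label{herm}
Let $F$ be a radial Schwartz function.
\begin{enumerate}
\item $|e_n|\lesssim\omega_n^{-1/4}\varpi$ and $\|\varpi e_n\|_{L^2}\lesssim1$.
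\item $\int Fe_n^2=\pi^{-1}\omega_n^{-1/2}\int_0^\infty F\,dr+O(\omega_n^{-1})$.
\item If $n_1+n_2=n_3+n_4$, then
\[
\int e_{n_1}e_{n_2}e_{n_3}e_{n_4}=\frac1{2\pi^2}\Big(\min_i\sqrt{\omega_{n_i}}+O(1)\Big)\prod_i\omega_{n_i}^{-1/4}.
\]
\item The numbers $(\omega_{n_1}\omega_{n_2}\omega_{n_3})^{1/4}\int Fe_{n_1}e_{n_2}e_{n_3}$ are bounded. They tend to $F(0)/(2^{3/2}\pi)$ when $n_3=n_1+n_2$ and $n_1,n_2\to\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $k=k_n=2\sqrt{\omega_n}$ and $p_n(r)=\pi\sqrt k\,re_n(r)=\pm\sqrt{\pi k/2}\,h_{2n+1}(r)$. Here $h_m$ are the normalized Hermite functions on $\R$, which are uniformly bounded. Thus $p_n^2\lesssim k$ and $\int p_n^2\,dr\lesssim k$. Since $e_n(0)^2=2\Gamma(n+\frac32)/(\pi^2n!)$, we have
\[
p_n''+(k^2-r^2)p_n=0,\qquad p_n(0)=0,\qquad p_n'(0)=kd_n,\quad d_n=1+O(k^{-2}).
\]
The function $p_n'^2+(k^2-r^2)p_n^2$ is nonincreasing. Hence $|p_n|\lesssim\min(kr,1)$ for $r\le k/2$, while $|p_n|\lesssim\sqrt r$ for $r\ge k/2$. This gives (1) and $\int_1^\infty p_n^4r^{-2}dr\lesssim1$. Variation of constants on $r\le k/2$ gives, for all $r$,
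\begin{equation}\label{sine}
|p_n(r)-d_n\sin kr|\lesssim r^3/k ,
\end{equation}
and (2) follows.

In (3), write $k_i$ for $k_{n_i}$. By \eqref{sine} on $r\le1$ and H\"older's inequality on $r\ge1$, the integral $\int\prod p_{n_i}\,r^{-2}dr$ differs by $O(1)$ from $\prod d_{n_i}$ times
\[
\int_0^\infty\prod_i\sin(k_ir)\frac{dr}{r^2}=-\frac\pi{16}\sum_{\iota\in\{\pm1\}^3}\iota_2\iota_3\iota_4\,|k_1+\iota_2k_2+\iota_3k_3+\iota_4k_4| .
\]
We may assume $k_1\le k_3\le k_4\le k_2$. Then $k_1^2+k_2^2=k_3^2+k_4^2$ implies $k_1+k_2\le k_3+k_4$, and the right side equals $\pi k_1/4$. This proves (3).

For (4), use \eqref{sine} and write the product of three sines as a sum of four. The integral $\int_0^\infty F\sin(ar)\,dr/r$ is bounded in $a$ and tends to $\frac\pi2F(0)$ as $a\to+\infty$. In the stated limit, $\int F\prod p_{n_i}\,dr/r$ therefore tends to $\frac\pi4F(0)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{wells}]
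Openness follows from Lemma \ref{herm}(1). For $W=-w(\cdot/a)$, Lemma \ref{herm}(1) and \eqref{sine} give
\[
2q^2\int e_0^2e_n^2\lesssim \frac{a^3}{k_n},\qquad -\int We_n^2\gtrsim\frac1{k_n}\int_0^{ca}p_n^2\,dr\gtrsim\frac{a^3}{k_n}\min(k_n^2,a^{-2}).
\]
This settles $n\ge n_0$ for small $a$, with $n_0$ independent of $a$. For fixed $n\ge1$, $a^{-3}\int(W+2q^2e_0^2)e_n^2$ tends, as $a\to0$, to a positive multiple of
\[
2\frac{\int e_0^2e_n^2}{\int e_0^4}-\frac{e_n(0)^2}{e_0(0)^2}=4^{-2n}\binom{4n+2}{2n+1}-\frac{\Gamma(n+\frac32)}{\Gamma(\frac32)\,n!}\le\frac54-\frac32<0 .
\]
Here we used the classical formula $\int_\R e^{-r^2}h_m^2=2^{-1/2}4^{-m}\binom{2m}m$.
\end{proof}

\subsection{The standing wave}
Put $\eps=\kappa/4$ and $u(t)=\sqrt\kappa\,e^{-3it}v(4t)$. Then \eqref{NLS} becomes
\begin{equation}\label{v}
i\partial_tv=\cN v+\eps(W+|v|^2)v .
\end{equation}
Let $P$ be the orthogonal projection onto $e_0^\perp$. A real function $Q$ is a stationary solution if
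\[
PQ=-\eps\cN^{-1}P\big((W+Q^2)Q\big),\qquad \la(W+Q^2)Q,e_0\ra=0 .
\]
At $\eps=0$, the function $qe_0$ with $q>0$ is a nondegenerate solution of this system. The implicit function theorem in $\cH^2$ and elliptic regularity give a solution with $Q=qe_0+O(\eps)$ in every $\cH^s$. In particular $Q(0)>0$. Set
\[
V=W+2Q^2,\qquad \nu_n=-\int Ve_n^2,\qquad A=-\frac1\pi\int_0^\infty V\,dr .
\]
Admissibility and Lemma \ref{herm} give, uniformly for small $\eps$,
\begin{equation}\label{nu}
A\simeq1,\qquad \nu_n\simeq\omega_n^{-1/2},\qquad \nu_n=A\omega_n^{-1/2}+O(\omega_n^{-1})\qquad(n\ge1).
\end{equation}
We expand the nonlinearity as $(W+|v+z|^2)(v+z)=(W+|v|^2)v+\cV[v]z+\mathcal C(v,z)$, where
\[
\cV[v]z=(W+2|v|^2)z+v^2\bar z,\qquad \mathcal C(v,z)=2v|z|^2+\bar vz^2+|z|^2z .
\]
The operator $\cV[v]$ is symmetric for $(\cdot,\cdot)$.

\subsection{Local smoothing}
We use mixed norms of the type introduced by Kenig--Ponce--Vega \cite{KPV}. On an interval $I$, or on $\T$, put $\|z\|_{LS}=\|z/\varpi\|_{L_x^\infty L^2_t}$ and $\|F\|_{LS^*}=\|\varpi F\|_{L^1_xL^2_t}$. H\"older's inequality gives
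\begin{equation}\label{holder}
\|Wz\|_{LS^*}\lesssim\|z\|_{LS},\qquad \|v_1v_2z\|_{LS^*}\le\|\varpi v_1\|_{L^2_xL^\infty_t}\|\varpi v_2\|_{L^2_xL^\infty_t}\|z\|_{LS}.
\end{equation}

\begin{lemma}\label{LS}
Let $|I|\le20$, $t'\in I$ and $r(t)=\int_{t'}^tS(t-\tau)F(\tau)d\tau$. Then
\[
\|S(t)f\|_{LS}\lesssim\|f\|_{\cH^{-1/2}},\qquad \|r\|_{LS}+\|r\|_{L^\infty_t\cH^{1/2}}\lesssim\|F\|_{LS^*}.
\]
\end{lemma}

\begin{proof}
The first bound is Parseval's identity in $t$ combined with Lemma \ref{herm}(1). The $\cH^{1/2}$ bound is its dual. For the $LS$ bound on $t\ge t'$, multiply by $e^{-(t-t')}$ and take the Fourier transform in $t$. By Lemma \ref{herm}(1),
\[
\big|(1+i(\tau+\cN))^{-1}f\big|\lesssim\varpi\|\varpi f\|_{L^1}\sum_n\omega_n^{-1/2}\la\tau+n\ra^{-1}\lesssim\varpi\|\varpi f\|_{L^1}.
\]
Plancherel's theorem and Minkowski's inequality conclude. The case $t\le t'$ is symmetric.
\end{proof}

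\section{A nondegenerate profile for the resonant equation}

Let $\X=L^2((0,\infty),(1+y^{3/2})dy)$, and note that $\X\subset L^1$. Functions in $\X$ are extended by zero to $y\le0$. With $y_3=y_1+y_2-y$, define
\[
\cT(f_1,f_2,f_3)(y)=\iint\sqrt{\min(y,y_1,y_2,y_3)}\,f_1(y_1)f_2(y_2)\overline{f_3(y_3)}\,dy_1dy_2 .
\]
Put $\cT(f)=\cT(f,f,f)$, $\mathcal E(f)=\int\cT(f)\bar f$ and $\Lambda=\frac54+y\partial_y$. Placing one factor in $L^1$ and two in $L^2$ gives
\begin{equation}\label{Tb}
|\cT(f_1,f_2,f_3)(y)|\lesssim\min(\sqrt y,1)\textstyle\prod_i\|f_i\|_\X .
\end{equation}

\begin{proposition}\label{profile}
There is a positive function $\varphi$ such that
\begin{gather}
(1+y^{3/2})\varphi=\cT(\varphi),\qquad \textstyle\int\varphi^2=\int y^{3/2}\varphi^2=\frac12\mathcal E(\varphi),\label{EL}\\
|(y\partial_y)^j\varphi|\lesssim_j\sqrt y\,\la y\ra^{-\infty}\qquad(j\ge0).\label{dec}
\end{gather}
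Moreover, the form $\mathfrak q(f)=\|f\|_\X^2-\Re\int\big(2\cT(f,\varphi,\varphi)+\cT(\varphi,\varphi,f)\big)\bar f$ satisfies, for complex $f\in\X$,
\begin{equation}\label{coer}
\mathfrak q(f)\ge c\|f\|_\X^2-C\Big|\int y^{3/2}\varphi f\Big|^2-C\Big|\int y^{1/2}(\Lambda\varphi)f\Big|^2 .
\end{equation}
\end{proposition}

We obtain $\varphi$ as a local maximizer of
\[
\cR(f)=\mathcal E(f)\Big/\Big(\int|f|^2\int y^{3/2}|f|^2\Big),
\]
which is invariant under dilations and under multiplication by constants. We first need some quantitative information on one integral operator. Let $p(\tau)=\tau^{3/2}+(1-\tau)^{3/2}\ge2^{-1/2}$ and
\[
Kf(\tau)=\frac4{p(\tau)}\int_0^{1/2}\sqrt{\min(\tau,\tau')}\,f(\tau')\,d\tau' .
\]
This is a nonnegative compact operator on $L^2((0,\frac12),p\,d\tau)$. Let $\lambda_1\ge\lambda_2\ge\cdots$ be its eigenvalues, and let $f_0=(\tau(1-\tau))^{3/4}$.

\begin{lemma}\label{fibre}
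We have $\lambda_2\le0.19\lambda_1$. The distance from $f_0$ to the first eigenspace is at most $0.05\|f_0\|$.
\end{lemma}

\begin{proof}
Put $\tau=k^2$ and $\tilde f=2kf$. The quadratic form of $K$ is $4\iint\min(k,k')\tilde f(k)\tilde f(k')$, and $\int\tilde f^2dk\le2\|f\|^2$. The kernel $\min(k,k')$ on $(0,2^{-1/2})$ has second eigenvalue $2/(9\pi^2)$. Hence $\lambda_2\le16/(9\pi^2)<0.181$.

Let $\lambda=1.075$ and $\phi=p\,(Kf_0-\lambda f_0)$. Writing $(1-\tau)^{3/4}=\sum c_j\tau^j$, we compute
\[
\phi=2B(\tfrac74,\tfrac74)\,\tau^{1/2}-\lambda\tau^{3/4}(1-\tau)^{9/4}-\tau^{9/4}\sum_{j\ge0}c_j\Big(\lambda+\frac2{(j+\frac74)(j+\frac94)}\Big)\tau^j,
\]
where $B$ is Euler's Beta function. Truncating the two series and rounding gives
\begin{align*}
\phi_0={}&0.50833\,\tau^{1/2}-1.075\,\tau^{3/4}\big(1-\tfrac94\tau+\tfrac{45}{32}\tau^2-\tfrac{15}{128}\tau^3\big)\\
&-\tau^{9/4}\big(1.58294-0.97408\,\tau-0.11255\,\tau^2\big).
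\end{align*}
The omitted terms all have the same sign and degree larger than $4$. At $\tau=\frac12$ the two tails are smaller than $0.0011$ and $0.0017$. Thus $|\phi-\phi_0|\le0.003(2\tau)^4+10^{-5}$. Termwise integration gives $\int_0^{1/2}\phi_0^2<2\cdot10^{-5}$; the value is about $1.6\cdot10^{-5}$. So $\int_0^{1/2}\phi^2\le0.0052^2$. Since $\|f_0\|^2=B(4,\frac52)=\frac{32}{1155}$,
\[
\|(K-\lambda)f_0\|^2\le\sqrt2\cdot0.0052^2\le0.04^2\|f_0\|^2 .
\]
Hence $\lambda_1\ge1.035$, and the distance is at most $0.04\|f_0\|/(1.075-0.181)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{profile}]
\textbf{Step 1: A spectral gap.}
Let $\varphi_0=y^{3/4}e^{-y/2}$. Let $y_1,y_2$ be independent Gamma variables of shapes $4$ and $\frac52$. Their densities are proportional to $y^{3/2}\varphi_0^2$ and $\varphi_0^2$. In Steps 1 and 2, $\|\cdot\|$ is the $L^2$ norm for their joint law. For real $f=\varphi_0(1+\eta)$, put
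\[
\eta_i=\eta(y_i),\qquad F_\eta=(1+\eta_1)(1+\eta_2),\qquad [\eta]^2=\|\eta_1\|^2+\|\eta_2\|^2\simeq\|\varphi_0\eta\|_\X^2 .
\]
Set $r=y_1+y_2$ and $\tau=y_1/r$. Up to a constant, $F\mapsto F\,\varphi_0\otimes\varphi_0$ is an isometry from the symmetric functions of $(y_1,y_2)$ onto $L^2(r^{5/2}dr)\otimes L^2((0,\frac12),p\,d\tau)$. In the latter space, $\|f\otimes f\|^2=\int f^2\int y^{3/2}f^2$, and $\mathcal E(f)$ is the quadratic form of $1\otimes K$ at $f\otimes f$. Hence, with $T=(1-K/\lambda_1)^{1/2}$,
\[
\cR(f)=\lambda_1\big(1-\|TF_\eta\|^2/\|F_\eta\|^2\big).
\]
The conditional expectation $\Pi=\mathbb E[\,\cdot\,|r]$ corresponds to the projection onto $f_0$. Lemma \ref{fibre} therefore gives
\begin{equation}\label{T}
0\le T\le1,\qquad\|T1\|\le0.05,\qquad\|TF\|\ge0.9\big(\|(1-\Pi)F\|-0.05\|F\|\big).
\end{equation}

Let $\mathsf V=\{\eta:\mathbb E\eta_1=\mathbb E\eta_2=0\}$. On this space $\|\eta_1+\eta_2\|=[\eta]$. We claim that
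\begin{equation}\label{gap}
\|T(\eta_1+\eta_2)\|\ge0.45[\eta],\qquad\eta\in\mathsf V .
\end{equation}
Let $a_n$ and $b_n$ be the coefficients of $\eta_1$ and $\eta_2$ in the orthonormal (Laguerre) polynomials of $y_1$ and $y_2$. In Pochhammer's notation,
\[
\mathbb E[y_1^n|r]=\alpha_n^2r^n,\qquad\mathbb E[y_2^n|r]=\beta_n^2r^n,\qquad \alpha_n^2=\frac{(4)_n}{(13/2)_n},\quad\beta_n^2=\frac{(5/2)_n}{(13/2)_n},
\]
and $\mathbb E[r^n|y_i]$ is a polynomial of degree $n$. So $\Pi$ maps the $n$-th orthonormal polynomials of $y_1$ and $y_2$ to $\alpha_n$ and $\beta_n$ times that of $r$. Since $\alpha_n^2+\beta_n^2\le\frac{23}{39}$ for $n\ge2$,
\[
\|(1-\Pi)(\eta_1+\eta_2)\|^2\ge\tfrac1{13}(\sqrt5a_1-\sqrt8b_1)^2+\tfrac{16}{39}z^2,\qquad z^2=\sum_{n\ge2}(a_n^2+b_n^2).
\]
The condition $\mathbb E\eta_1=0$ says that $\eta_2$ is orthogonal to $y_2^{3/2}$. This function has variance $\frac{315}8-\frac{64}\pi$, and its coefficient of degree one has square $\frac{288}{5\pi}$. Hence $25b_1^2\le z^2$. For $c=0.55^2$ we have
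\[
(\tfrac5{13}-c)\big(\tfrac8{13}-c+25(\tfrac{16}{39}-c)\big)>0.246>\tfrac{40}{169}.
\]
Therefore $\|(1-\Pi)(\eta_1+\eta_2)\|\ge0.55[\eta]$, and \eqref{gap} follows from \eqref{T}.

\smallskip\noindent\textbf{Step 2: A local maximizer.}
Let $\mathsf C=\{\eta\in\mathsf V:[\eta]\le0.16,\ \eta\ge-1\}$, a closed convex set. Let $\delta\le0.05^2$ be the infimum of $\|TF_\eta\|^2/\|F_\eta\|^2$ on $\mathsf C$, and let $\mathsf d$ be the quadratic form of $T^2-\delta$.

Take $\eta\in\mathsf C$ and $\psi\in\mathsf V$ with $[\psi]\le0.16$. Then $F_{\eta\pm\psi}=F_*\pm\Psi$, where
\[
F_*=F_\eta+\psi_1\psi_2,\qquad\Psi=\psi_1+\psi_2+\psi_1\eta_2+\eta_1\psi_2 .
\]
We have $\|\psi_1\psi_2\|\le\frac12[\psi]^2$ and $\|\Psi\|\le1.16[\psi]$. By \eqref{gap}, $\|T\Psi\|\ge0.29[\psi]$. If $\|(T^2-\delta)F_{\eta\pm\psi}\|\le0.052$, it follows that
\begin{equation}\label{mid}
\begin{aligned}
\tfrac12\mathsf d(F_{\eta+\psi})&+\tfrac12\mathsf d(F_{\eta-\psi})-\mathsf d(F_\eta)=\mathsf d(\Psi)+2\mathsf d(F_*,\psi_1\psi_2)-\mathsf d(\psi_1\psi_2)\\
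&\ge(0.0841-0.0034-0.052-0.0064)[\psi]^2\ge0.02[\psi]^2 .
\end{aligned}
\end{equation}
If $\eta\in\mathsf C$ has quotient at most $0.05^2$, then $\|(T^2-\delta)F_\eta\|\le\|TF_\eta\|\le0.051$. So \eqref{mid} applies to two terms of a minimizing sequence and their midpoint, at which $\mathsf d\ge0$. The sequence is therefore Cauchy, and converges to a minimizer $\eta$.

Suppose that $[\eta]=0.16$. Put $x=T(\eta_1+\eta_2)$, $a=T(1+\eta_1\eta_2)$ and $b=2T(\eta_1\eta_2)$. Since $2\la x+a,x+b\ra\ge\|x\|^2-\|a\|^2-\|b\|^2$,
\[
\tfrac d{dt}\mathsf d(F_{t\eta})\big|_{t=1}\ge0.072^2-0.0628^2-0.0256^2-2\cdot0.05^2\cdot0.026>0 .
\]
This contradicts minimality, so $[\eta]<0.16$.

Let $\varphi=\varphi_0(1+\eta)\ge0$. The two conditions $c\varphi(\ell\,\cdot)\in\varphi_0(1+\mathsf V)$ have, at $(c,\ell)=(1,1)$, a Jacobian equal up to sign to
\[
\tfrac34-\tfrac12\mathbb E[\eta_1y_1-\eta_2y_2]\ge\tfrac34-\tfrac12\sqrt{13/2}\cdot0.16>0 .
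\]
Hence a dilation and a multiplication move every $f\ge0$ near $\varphi$ into $\varphi_0(1+\mathsf C)$. As $\cR(f)\le\cR(|f|)$, the function $\varphi$ is a local maximizer of $\cR$ in $\X$. By \eqref{mid} with small $\psi$, the form $-\cR''(\varphi)$ is coercive on a subspace of codimension two of the real functions. We now dilate $\varphi$ and multiply it by a constant so that the second part of \eqref{EL} holds. The first part is then the Euler--Lagrange equation.

\smallskip\noindent\textbf{Step 3: Regularity and positivity.}
The two integral operators in $\mathfrak q$ have bounded kernels, and $(1+y^{3/2})^{-1}$ is integrable. So $\mathfrak q$ is a compact perturbation of $\|\cdot\|_\X^2$. Choose finitely many real $\chi_i\in C_c^\infty(0,\infty)$ such that $\mathfrak q(f)+\sum|\int\chi_if|^2$ is coercive. The function $\varphi_\ell=\ell^{5/4}\varphi(\ell\,\cdot)$ solves
\[
(1+(\ell y)^{3/2})f-\cT(f)+\textstyle\sum\chi_i\int\chi_if=\sum\chi_i\int\chi_i\varphi_\ell .
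\]
The right side is smooth in $\ell$. By the implicit function theorem, $\ell\mapsto\varphi_\ell\in\X$ is smooth near $1$, so $\Lambda^j\varphi\in\X$ for all $j$. Differentiating the equation in $\ell$ and using \eqref{Tb} gives \eqref{dec} for $y\le1$.

Since $y\le y_1+y_2$ in $\cT$, we have $\la y\ra^l\cT(\varphi)\lesssim\|\la y\ra^l\varphi\|_{L^1}$. With \eqref{EL}, induction on $l\in\frac14\mathbb N$ shows that $\varphi$ decays rapidly. Interpolation gives \eqref{dec} for $y\ge1$. By \eqref{EL}, the nonempty open set $O=\{\varphi>0\}$ contains every positive element of $O+O-O$. Hence $O=(0,\infty)$.

\smallskip\noindent\textbf{Step 4: Proof of \eqref{coer}.}
It suffices to prove coercivity when both integrals in \eqref{coer} vanish. Real and imaginary parts decouple. Note that
\begin{equation}\label{trans}
\textstyle\int y^{3/2}\varphi\Lambda\varphi=0,\qquad\int y^{1/2}\varphi\Lambda\varphi=\frac12\int y^{1/2}\varphi^2>0 .
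\end{equation}
Write $I_0=\int|f|^2$, $I_1=\int y^{3/2}|f|^2$ and $m=I_0(\varphi)$. The form $\mathfrak q$ is the quadratic term in the Taylor expansion at $\varphi$ of
\[
I_0+I_1-\tfrac12\mathcal E=m-m^{-1}(I_0-m)(I_1-m)+\tfrac12I_0I_1\,(\cR(\varphi)-\cR).
\]
So $\mathfrak q=-\frac{m^2}4\cR''(\varphi)$ on real $f$ with $\int y^{3/2}\varphi f=0$. The kernel of $\cR''(\varphi)$ contains $\varphi$ and $\Lambda\varphi$. By Step 2, $-\cR''(\varphi)$ controls the squared distance to their span. By \eqref{trans}, no nonzero element of this span satisfies both constraints. This settles the real part.

For real $\eta$, equation \eqref{EL} gives, with $y_4=y_1+y_2-y_3$,
\[
\mathfrak q(i\varphi\eta)=\frac14\iiint\sqrt{\min_iy_i}\;\prod_{i=1}^4\varphi(y_i)\,\big(\eta(y_1)+\eta(y_2)-\eta(y_3)-\eta(y_4)\big)^2 .
\]
This is nonnegative and vanishes only for affine $\eta$. By \eqref{trans}, the constraints exclude nonzero affine $\eta$. Compactness then gives coercivity.
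\end{proof}

\section{Construction of the approximate solution}

Let $N$ be a large real parameter. For functions of $(N,\theta,x)$ with $\theta\in\T$, write $f'=N\partial_Nf$ and $D=i\partial_\theta$. In this section, pairings and integrals of such functions are over $\T\times\R^3$. Put
\begin{gather*}
\cF(U)=\eps^{-1}(\cN-D)U+(W+|U|^2)U,\qquad M(U)=(U,U),\qquad J(U)=(DU,U),\\
h(U)=\eps^{-1}((\cN-D)U,U)+\textstyle\int\big(W|U|^2+\frac12|U|^4\big),
\end{gather*}
so that $dh(U)f=2(\cF(U),f)$. If
\begin{equation}\label{ode}
\dot\gamma=\eps\mu(N),\qquad\dot\theta=1+\eps b(N),\qquad\dot N=\eps\alpha(N)N,
\end{equation}
then $e^{-i\gamma}U(N,\theta)$ solves \eqref{v} up to the error $\eps e^{-i\gamma}R$, where
\begin{equation}\label{R}
R=\cF(U)-\mu U-bDU-i\alpha U' .
\end{equation}
Our aim is to make $R$ vanish to infinite order as $N\to\infty$.

\subsection{Function spaces}
Let $\rho_n=\omega_n^{-1/2}+N^{-3/2}\omega_n\gtrsim N^{-1/2}$. For functions of $x$, put $\|f\|_\rho^2=\sum\rho_n|f_n|^2$, and let $\|\cdot\|_{1/\rho}$ be the dual norm. For $f=\sum f_{kn}e^{-ik\theta}e_n$, let $f^d$ be the part with $k=n$, let $f^o=f-f^d$, and put
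\[
\|f\|_X^2=\sum_n\rho_n|f_{nn}|^2+\eps^{-1}\sum_{k\ne n}|n-k||f_{kn}|^2 .
\]
Let $X^*$ be the dual space, and let $\Gamma$ denote any product of the operators $N\partial_N$ and $N^{-1}\partial_\theta$. For smooth families defined for large $N$, we write
\[
f\in\cA^m\ \text{ if }\ \|\Gamma f\|_X\lesssim_\Gamma N^{m-\frac34},\qquad F\in\cB^m\ \text{ if }\ \|\Gamma F\|_{X^*}\lesssim_\Gamma N^{m-\frac34} .
\]
A scalar $c$ belongs to $\Sigma^m$ if $|\Gamma c|\lesssim_\Gamma N^m$. By interpolation, a member of one of these classes which obeys the bound of order $m'$ for $\Gamma=1$ has order $m'+$. A family is \emph{negligible} in a given space if all its derivatives are $O(N^{-\infty})$ there, uniformly in $\theta$. Thus $\cA^{-\infty}$ and $\cB^{-\infty}$ consist of the families negligible in $\cH^1$ and in $\cH^{-1}$.

It is immediate that $\cA^m\subset\cB^{m+1/2}$, that $D\cA^m\subset\cA^{m+1}$, and that $f^o\in\cB^m$ when $f\in\cA^m$. Also $\la\cA^m,\cB^{m'}\ra\subset\Sigma^{m+m'-3/2}$.

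\begin{lemma}\label{calc}
\begin{enumerate}
\item $\|f\|_{LS}\le C(\|f^d\|_X+\sqrt\eps\|f^o\|_X)$, with an absolute constant $C$.
\item If $f\in\cA^m$, then $\|\varpi f\|_{L^2_xL^\infty_\theta}\lesssim N^m$. Uniformly in $\theta$,
\[
\|f\|_{\cH^1}\lesssim N^m,\qquad\|f\|_{L^2_x}\lesssim N^{m-\frac12},\qquad\|f\|_{\cH^{-1/2}}\lesssim N^{m-\frac34+}.
\]
\item $W\cA^m\subset\cB^m$ and $\cA^{m_1}\cA^{m_2}\cA^{m_3}\subset\cB^{m_1+m_2+m_3}$. Any factor may be conjugated. One or two factors may be replaced by $Q$, counted with order $0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from Parseval's identity, Lemma \ref{herm}(1) and the bound $\sum_{n\ne k}\omega_n^{-1/2}|n-k|^{-1}\lesssim1$.

For (2), let $f^{(k)}$ be the $k$-th harmonic in $\theta$. On $n\le2|k|$ use $\|\varpi e_n\|_{L^2}\lesssim1$ and Cauchy--Schwarz. On $n>2|k|$ use Hardy's inequality and $\omega_n\lesssim|n-k|$. This gives $\|\varpi f^{(k)}\|_{L^2}\lesssim\la k\ra^{1/4}\|f^{(k)}\|_X$. The sum over $k$ is $\lesssim N^{3/4}\|\la D/N\ra f\|_X\lesssim N^m$. For fixed $\theta$ and any weights $a_n\ge0$, Cauchy--Schwarz in $k$ gives
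\[
\sum_na_n|f_n(\theta)|^2\lesssim\sup_n\Big[a_n\big(\rho_n^{-1}+\la n/N\ra^{-1}\log N\big)\Big]\,\|\la D/N\ra f\|_X^2 .
\]
Take $a_n=\omega_n$, $1$ and $\omega_n^{-1/2}$.

Part (3) follows from \eqref{holder}, parts (1) and (2), and the Leibniz rule.
\end{proof}

\subsection{The first approximation}
Define
\[
g=\pi\sqrt{2A}\,N^{-5/4}\sum_{n\ge1}\omega_n^{1/4}\varphi(\omega_n/N)\,e_n,\qquad G=iS(\theta)g,\qquad G_\sigma=e^{i\sigma}G,
\]
and set
\[
b_0=AN^{-3/2},\qquad J_*=2\pi^2A\int\varphi^2,\qquad Z=\int Q\,|Sg|^2Sg,\qquad\cV_0=\cV[Q+G].
\]
By \eqref{dec}, $G\in\cA^0$ and $\sum g_n\lesssim1$. In particular $\|\varpi(Q+G)\|_{L^2_xL^\infty_\theta}$ is bounded independently of $\eps$ and $N$.

\begin{lemma}\label{first}
\begin{enumerate}
\item $R_0(\sigma):=\cF(Q+G_\sigma)-b_0DG_\sigma$ is a trigonometric polynomial in $\sigma$ with coefficients in $\cB^{-1/5}$.
\item $Z$ is real, $Z\in\Sigma^{-7/4}$, and $N^{7/4}Z$ has a positive limit.
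\item $J(G)-J_*\in\Sigma^{-2/5}$. The quantity $h(Q+G_\sigma)-h(Q)+2Z\sin\sigma$ does not depend on $\sigma$ and lies in $\Sigma^{-19/10}$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{dec}, the integrands below are H\"older continuous of exponent $\frac12$ and decay rapidly. Their Riemann sums of mesh $1/N$ therefore have error $O(N^{-1/2})$.

(1) Since $\cF(Q)=0$ and $DG=\cN G$,
\[
R_0=e^{i\sigma}\big(VG+|G|^2G-b_0DG\big)+e^{-i\sigma}Q^2\bar G+2Q|G|^2+e^{2i\sigma}QG^2 .
\]
Each coefficient $F$ lies in $\cB^0$. We claim that
\begin{equation}\label{Fkn}
|F_{kn}|\lesssim\omega_n^{-1/4}\la k/N\ra^{-\infty}\times\begin{cases}N^{-5/4},&k\ne n,\\N^{-3/2},&k=n.\end{cases}
\end{equation}
For $k\neq n$, the value of $k$ determines the index $l$ in one factor $G$ from the other indices. Bound this factor by $g_l|e_l|\lesssim N^{-5/4}\varpi\la l/N\ra^{-\infty}$, and bound $e_n$ by $\omega_n^{-1/4}\varpi$. The remaining factors are handled by $\|\varpi e_l\|_{L^2}\lesssim1$ and $\sum\la l/N\ra^jg_l\lesssim_j1$.

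For $k=n$, the term $Q^2\bar G$ does not contribute, and Lemma \ref{herm}(4) handles $Q|G|^2$ and $QG^2$. By \eqref{nu} and Lemma \ref{herm}(3), the first coefficient has diagonal entries
\[
i\pi\sqrt{2A}\,AN^{-5/4}\omega_n^{-1/4}\Big[\cT(\varphi)(y)-(1+y^{3/2})\varphi(y)+O\big(N^{-1/2}\la y\ra^{-\infty}\big)\Big],\qquad y=\frac{\omega_n}N .
\]
So \eqref{Fkn} follows from \eqref{EL}. It gives $\|F\|_{X^*}^2\lesssim N^{-2}\log N$, whence $F\in\cB^{-1/4+}$.

(2) We have $Z=\sum g_{n}g_{l}g_{n+l}\int Qe_ne_le_{n+l}$. By Lemma \ref{herm}(4), $Z\in\Sigma^{-7/4}$, and $N^{7/4}Z$ tends to a positive multiple of $Q(0)\iint\varphi(y_1)\varphi(y_2)\varphi(y_1+y_2)$.

(3) We have $J(G)=\sum ng_n^2=J_*+O(N^{-1/2})$ and
\[
h(Q+G_\sigma)-h(Q)+2Z\sin\sigma=\tfrac12\|G\|_{L^4}^4-\sum\nu_ng_n^2 .
\]
The right side equals $2\pi^2A^2N^{-3/2}\big(\frac12\mathcal E(\varphi)-\int\varphi^2+O(N^{-1/2})\big)$. This is $O(N^{-2})$ by \eqref{EL}.
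\end{proof}

Put $\xi_1=e_0$, $\xi_2=N^{-3/4}\cN g$ and $\xi_3=N^{1/4}g'$. Since $y\varphi$ and $\Lambda\varphi$ are linearly independent, the Gram matrix of the $\xi_i$ for $\|\cdot\|_{1/\rho}$ has an invertible limit.

\begin{lemma}\label{disc}
For large $N$, with $c,C>0$ independent of $\eps$ and $N$,
\[
\mathfrak q_N(f):=b_0(\cN f,f)-(\cV_0Sf,Sf)\ge c\|f\|_\rho^2-C\sum_i|\la f,\xi_i\ra|^2 .
\]
\end{lemma}

\begin{proof}
By \eqref{holder}, $\mathfrak q_N$ is uniformly bounded for $\|\cdot\|_\rho$. So we may assume $\la f,e_0\ra=0$. The function $\varpi\sup_\theta|G|$ is bounded in $L^2$ and is $O(N^{-1/4}\varpi^2)$, so it tends weakly to zero. Hence the terms of $\cV_0$ containing both $Q$ and $G$ contribute $o(1)\|f\|_\rho^2$. The term $Q^2\bar z$ has zero average in $\theta$. What remains is
\[
\sum(\nu_n+b_0n)|f_n|^2-\int\Big(2|G|^2|Sf|^2+\Re\,G^2\overline{Sf}^{\,2}\Big).
\]
Write $f_n=i(A/N\nu_n)^{1/2}\psi_n$. Let $\psi\in\X$ equal $\psi_n$ on $[\frac nN,\frac{n+1}N)$. By \eqref{nu}, the sum is $(A+o(1))\|\psi\|_\X^2\simeq\|f\|_\rho^2$.

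The integral is given by two integral operators acting on $\psi$. By Lemma \ref{herm}(3), their kernels converge uniformly to $A$ times the kernels in $\mathfrak q$. Here the factors $(A/\nu_n)^{1/2}\omega_n^{-1/4}=1+O(\omega_n^{-1/2})$ are harmless, because the limit kernels are $O(\sqrt{\min(y,y',1)})$. As $\X\subset L^1$, we get $\mathfrak q_N(f)=A\mathfrak q(\psi)+o(1)\|\psi\|_\X^2$.

In the same way, $\la f,\xi_2\ra$ and $\la f,\xi_3\ra$ are nonzero constant multiples of the two integrals in \eqref{coer}, up to $o(1)\|\psi\|_\X$. The lemma follows from \eqref{coer}.
\end{proof}

\subsection{Correction to all orders}
Let
\[
\mathcal L\psi=\eps^{-1}(\cN-D)\psi-b_0D\psi^d+\cV_0\psi,
\]
and let $\zeta_1=N^{-3/4}Q$, $\zeta_2=N^{-3/2}DG$, $\zeta_3=N^{-1/2}iG'$. These three vectors belong to $\cB^0$.

\begin{lemma}\label{inv}
Let $\eps$ be small. Given $F\in\cB^m$ and complex $c_1,c_2,c_3\in\Sigma^m$, the system
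\[
\mathcal L\psi-\textstyle\sum_i\ell_i\zeta_i=F,\qquad N^{3/2}\la\psi,\zeta_i\ra=c_i
\]
has, for large $N$, a unique solution $(\psi,\ell)\in X\times\mathbb C^3$. It satisfies $\psi\in\cA^m$ and $\ell_i\in\Sigma^m$.
\end{lemma}

\begin{proof}
Consider the real-linear map $(N^{3/4}\psi,\ell)\mapsto(N^{3/4}F,c)$ from $X\times\mathbb C^3$ to $X^*\times\mathbb C^3$. Replace $\cV_0\psi$ by $(\cV_0\psi^d)^d$, and replace $Q$ by $qe_0$ in $\zeta_1$. By Lemma \ref{calc}(1), this changes the map by $O(\sqrt\eps)$.

The new system decouples. Off the diagonal it is the isometry $\eps^{-1}(\cN-D)$. On the diagonal it is the form $-\mathfrak q_N$ with constraints and multipliers along the $\xi_i$. By Lemma \ref{disc}, the Lax--Milgram lemma and the independence of the $\xi_i$, its inverse is bounded uniformly in $\eps$ and $N$. So the original map has a uniformly bounded inverse.

The derivatives $\Gamma$ of the coefficients of the system obey the same bounds as the coefficients. Differentiating the system and arguing by induction gives the bounds on $\Gamma\psi$ and $\Gamma\ell$.
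\end{proof}

\begin{proposition}\label{app}
There are $U\in Q+G+\cA^{-1/8}$ and real functions
\[
\mu\in\Sigma^{-19/20},\qquad b\in b_0+\Sigma^{-17/10},\qquad\alpha\in\Sigma^{-3/4},\quad N^{3/4}\alpha\to\alpha_*>0,
\]
such that $R$ in \eqref{R} is negligible in $\cH^2$, and $M(U)'$ and $J(U)'$ are negligible. Moreover $\sup_\theta\|\Gamma U\|_{\cH^2}\lesssim_\Gamma N^{1/2}$.
\end{proposition}

\begin{proof}
\textbf{Step 1: Iteration with complex parameters.}
Take $\psi\in\cA^{-1/5}$, complex $\ell_i\in\Sigma^{-1/5}$ and real $\sigma\in\Sigma^{-1/8}$. Put
\[
U=Q+G_\sigma+\psi,\qquad\mu=N^{-3/4}\ell_1,\qquad b=b_0+N^{-3/2}\ell_2,\qquad\alpha=N^{-1/2}\ell_3 .
\]
Then $R=\mathcal L\psi-\sum\ell_i\zeta_i-F$, where
\begin{align*}
F={}&-R_0(\sigma)+b_0D\psi^o-(\cV[Q+G_\sigma]-\cV_0)\psi-\mathcal C(Q+G_\sigma,\psi)\\
&+\mu(U-Q)+(b-b_0)D(U-G)+i\alpha(U-G)' .
\end{align*}
Define also $c_3=0$ and
\begin{gather*}
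c_1=-\tfrac12N^{3/4}M(G_\sigma+\psi),\qquad c_2=\tfrac12\big(J_*-J(G)-J(\psi)\big)-\big(\psi,D(G_\sigma-G)\big),\\
\Theta=h(U)-h(Q)-b_0(J(U)-J_*)+2Z\sin\sigma .
\end{gather*}
By Lemmas \ref{calc} and \ref{first}, $F\in\cB^{-1/5}$ and $c_i\in\Sigma^{-1/5}$. The function $\Theta$ is the sum of a fixed element of $\Sigma^{-19/10}$, of $2(R_0(\sigma),\psi)$, and of terms of degree at least two in $\psi$. So $\Theta\in\Sigma^{-19/10}$.

Let $(\tilde\psi,\tilde\ell)$ be given by Lemma \ref{inv} with these $F$ and $c$, and let $\tilde\sigma=\arcsin(\Theta/2Z)\in\Sigma^{-3/20}$. The map $(\psi,\ell,\sigma)\mapsto(\tilde\psi,\tilde\ell,\tilde\sigma)$ preserves our set of triples.

Say that a difference of two triples has order $m$ if it lies in $\cA^m\times(\Sigma^m)^3\times\Sigma^{m+1/8}$. In $F$ and $c$, a variation of $(\psi,\ell)$ gains at least $\frac18$ in order, and a variation of $\sigma$ gains at least $\frac15$. In $\Theta/Z$, a variation of $\psi$ loses at most $\frac14-\frac15=\frac1{20}$, and a variation of $\sigma$ gains $\frac3{20}$. Hence the map sends differences of order $m$ to differences of order $m-\frac3{40}$.

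Iterate from zero, and sum the successive differences asymptotically by Borel's lemma. This gives a fixed point modulo order $-\infty$. For this triple,
\begin{equation}\label{cons}
R\in\cB^{-\infty},\qquad M(U)-M(Q),\ \ J(U)-J_*,\ \ h(U)-h(Q)\ \in\ \Sigma^{-\infty}.
\end{equation}

\smallskip\noindent\textbf{Step 2: The parameters are real.}
Put $\Xi=(\Im\mu)\,iU+(\Im b)\,iDU-(\Im\alpha)\,U'$. Then
\[
\Xi+R=\cF(U)-(\Re\mu)U-(\Re b)DU-i(\Re\alpha)U' .
\]
The real pairings of the right side with $iU$, $iDU$ and $U'$ are
\[
-\tfrac12(\Re\alpha)M',\qquad-\tfrac12(\Re\alpha)J',\qquad\tfrac12\big(h'-(\Re\mu)M'-(\Re b)J'\big).
\]
By \eqref{cons} these are negligible. Hence $(\Xi,\Xi)$ is negligible, and $\Xi\in\cB^{-\infty}$. We may therefore replace $\mu,b,\alpha$ by their real parts.

\smallskip\noindent\textbf{Step 3: The speed.}
Pair \eqref{R} with $iG_\sigma$. Differentiating $\Theta$ in $\sigma$ at fixed $\psi$ gives
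\[
(\cF(U)-b_0DU,iG_\sigma)\in-Z\cos\sigma+\Sigma^{-19/10}.
\]
The terms $\mu(\psi,iG_\sigma)$ and $(b-b_0)(D\psi,iG_\sigma)$ also lie in $\Sigma^{-19/10}$. Thus
\[
\alpha\,\big((G',G)+(\psi',G_\sigma)\big)\in-Z\cos\sigma+\Sigma^{-19/10}.
\]
Here $N(G',G)\to-\pi^2A\int\sqrt y\,\varphi^2$ by \eqref{trans}, and $(\psi',G_\sigma)\in\Sigma^{-6/5}$. The assertions on $\alpha$ follow from Lemma \ref{first}(2).

\smallskip\noindent\textbf{Step 4: Regularity in $x$.}
Replace $U$ by $U-\eps(\cN+1)^{-1}R$. The change is negligible in $\cH^1\subset L^6$, and the new $R$ is negligible in $L^2$. Solving \eqref{R} for $\cN U$ and using Lemma \ref{calc}(2) gives $\|\Gamma U\|_{\cH^2}\lesssim N^{1/2}$. Make the same replacement once more. As $\cH^2$ is an algebra, $R$ becomes negligible in $\cH^2$.
\end{proof}

\section{Modified energy and polynomial growth of Sobolev norms}

Let $(\gamma,\theta,N)(t)$ solve \eqref{ode} for large $t$, with $N$ large. Then
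\begin{equation}\label{Nt}
N(t)^{3/4}=\big(\tfrac34\eps\alpha_*+o(1)\big)\,t .
\end{equation}
So $\dot\gamma=O(t^{-19/15})$, and we normalize $\gamma(+\infty)=0$. Put $v_a=e^{-i\gamma}U(N,\theta)$ and $\cV(t)=\cV[v_a(t)]$. Let $\Phi(t,t')$ be the real-linear propagator of
\begin{equation}\label{lin}
i\dot z=\cN z+\eps\cV(t)z .
\end{equation}
It acts on $L^2$ and on $\cH^2$, and it preserves the symplectic form $(z_1,iz_2)$.

\begin{proposition}\label{poly}
For small $\eps$ there are $T_0$ and $C$ such that $\|\Phi(t,t')\|_{\cH^2\to\cH^2}\le Ct'^{\,C}$ for $T_0\le t\le t'$.
\end{proposition}

From now on constants may depend on $\eps$, except those called $C_0$.

\subsection{Almost conservation of the modified energy}
For large $j$, define $t_j$ by $\theta(t_j)=2\pi j$. On $I_j=[t_j,t_{j+2}]$ we evaluate all norms at $N=N(t_j)$. Note that $N^{3/4}\simeq j$. The numbers $\delta_j=2\pi-(t_{j+1}-t_j)$ satisfy
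\[
\delta_j=(2\pi\eps+o(1))\,b_0,\qquad\delta_{j+1}/\delta_j=1+O(1/j).
\]
Put $\|f\|_E^2=\|f\|_\rho^2+N^{-3}\|f\|_{\cH^2}^2$. Comparing weights gives
\begin{equation}\label{wts}
\|f\|_{L^2}\lesssim N^{1/4}\|f\|_E,\qquad N^{-3/2}\|\cN f\|_{\cH^{-1/2}}\lesssim N^{-3/8}\|f\|_E .
\end{equation}
For $f\in\cH^2$, let $z$ solve \eqref{lin} with $z(t_j)=f$. The modified energy is
\[
\cQ_j(f)=\big(z(t_{j+1}),iz(t_j)\big)+\delta_j^2\|\dot z(t_j)\|_{L^2}^2 .
\]
The first term would be exactly conserved if $\cV$ were periodic. The second restores positivity on the modes $n\gtrsim1/\delta_j$.

\begin{lemma}\label{period}
Let $z$ be an $\cH^2$ solution of \eqref{lin}. Then $\|z(t)\|_E\lesssim\|z(t')\|_E$ for $t,t'\in I_j$, and
\begin{gather}
\|z(t_{j+1})-z(t_j)\|_{1/\rho}\lesssim\|z(t_j)\|_\rho,\label{step}\\
\big|\cQ_{j+1}(z(t_{j+1}))-\cQ_j(z(t_j))\big|\lesssim j^{-1}\|z(t_j)\|_E^2 .\label{incr}
\end{gather}
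\end{lemma}

\begin{proof}
Apply Lemma \ref{calc}(2) to $U-Q-G$ and its derivatives. On $I_j$ this gives
\begin{equation}\label{va}
\|\varpi(v_a-Q-G(N(t_j),\theta(t)))\|_{L^2_xL^\infty_t}=o(1),\qquad\|\varpi\dot v_a\|_{L^2_xL^\infty_t}\lesssim N .
\end{equation}
Let $f=z(t')$ and $r=z-S(t-t')f$. For small $\eps$, Lemma \ref{LS} and \eqref{holder} give
\begin{equation}\label{duh}
\|z\|_{LS}\le C_0\|f\|_{\cH^{-1/2}},\qquad\|r\|_{LS}+\|r\|_{L^\infty_t\cH^{1/2}}\le C_0\eps\|f\|_{\cH^{-1/2}} .
\end{equation}
Since $\|v_a\|_{L^\infty}^2\lesssim\|v_a\|_{\cH^1}\|v_a\|_{\cH^2}\lesssim N^{1/2}$, we also have
\begin{equation}\label{zdot}
N^{-3/2}\|i\dot z-\cN z\|_{L^2}\lesssim N^{-3/4}\|f\|_E .
\end{equation}
The function $\dot z$ solves \eqref{lin} with the source $\eps\dot\cV z$, and $\|\dot\cV z\|_{LS^*}\lesssim N\|f\|_E$. Lemma \ref{LS}, \eqref{wts} and \eqref{zdot} give $N^{-3/2}\|\dot z\|_{LS}\lesssim N^{-3/8}\|f\|_E$. Hence
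\begin{equation}\label{high}
N^{-3}\big|\|\dot z(t)\|_{L^2}^2-\|\dot z(t')\|_{L^2}^2\big|\lesssim N^{-3}\|\dot z\|_{LS}\big(\|\dot z\|_{LS}+N\|f\|_E\big)\lesssim j^{-1}\|f\|_E^2 .
\end{equation}
With \eqref{zdot}, this bounds $N^{-3/2}\|z(t)\|_{\cH^2}$. The rest of the $E$ norm is bounded by \eqref{duh} and $\|r\|_{\cH^1}^2\le\|r\|_{L^2}\|r\|_{\cH^2}$. Taking $t'=t_j$, we have $z(t_{j+1})=e^{i\delta_j\cN}f+r(t_{j+1})$, and \eqref{step} follows.

The estimate \eqref{high} controls the change of the second term of $\cQ_j$. For the first term, define $t^+$ by $\theta(t^+)=\theta(t)+2\pi$. Then $dt^+/dt=1+O(N^{-3/2}/j)$. Both $\gamma$ and $\log N$ change by $O(1/j)$ between $t$ and $t^+$, so $\|\varpi(v_a(t^+)-v_a(t))\|_{L^2_xL^\infty_t}\lesssim1/j$. Finally,
\begin{align*}
\frac d{dt}\big(z(t^+),iz(t)\big)={}&\Big(1-\frac{dt^+}{dt}\Big)\big((\cN+\eps\cV(t^+))z(t^+),z(t)\big)\\
&+\eps\big((\cV(t)-\cV(t^+))z(t^+),z(t)\big).
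\end{align*}
By \eqref{holder} and \eqref{duh}, the integral over $[t_j,t_{j+1}]$ is $O(j^{-1})\|f\|_E^2$. This proves \eqref{incr}.
\end{proof}

\subsection{The neutral directions}
Consider
\[
T_1=ie^{-i\gamma}U,\qquad T_2=e^{-i\gamma}\partial_\theta U,\qquad T_3=e^{-i\gamma}(\alpha U'-i\mu U+b\partial_\theta U),
\]
so that $\dot v_a=T_2+\eps T_3$. Adding constants to $\gamma$, $\theta$ or $t$ gives another approximate solution. Hence each $T_i$ solves \eqref{lin} up to an error negligible in $\cH^2$. Moreover,
\begin{equation}\label{iso}
(T_i,iT_k)_{L^2_x}=O(t^{-\infty}).
\end{equation}
To see this, regard the left side as a function $\Omega(N,\theta)$. Its mean in $\theta$ is a combination of $M(U)'$ and $J(U)'$, so it is negligible. Conservation of the symplectic form shows that $(1+\eps b)\partial_\theta\Omega+\eps\alpha\Omega'$ is negligible too. Thus, if all $(N\partial_N)^l\Omega$ are $O(N^m)$, then they are $O(N^{m-3/4})$. They are $O(N)$, and \eqref{iso} follows by iteration.

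The real span of the $T_i$ is also that of
\[
Y_1=T_1,\qquad Y_2=N^{-1/4}T_2,\qquad Y_3=N^{3/4}e^{-i\gamma}U' .
\]
Put $Y_1^*=Y_1$, and $Y_i^*=N^{-1/2}Y_i$ for $i=2,3$. By Lemma \ref{calc}(2) and Proposition \ref{app},
\begin{equation}\label{Y}
\|Y_i\|_E+\|Y_i^*\|_{1/\rho}\lesssim1,\qquad N^{-3/2}\|Y_i^*\|_{\cH^2}+\|Y_i^*(t_{j+1})-Y_i^*(t_j)\|_{1/\rho}\lesssim j^{-1}.
\end{equation}
At $t_j$, the vectors $e^{i\gamma}Y_i^*$ differ from $iQ$, $\xi_2$, $i\xi_3$ by $o(N^{-1/4})$ in $L^2$, hence by $o(1)$ in $\|\cdot\|_{1/\rho}$. So the matrix $(Y_i,Y_k^*)(t_j)$ is bounded, its diagonal entries have positive limits, and its entries with $i<k$ tend to zero. In particular its inverse is bounded.

Let $E_j\subset\cH^2$ be the set of $f$ with $\la f,Y_i(t_j)\ra=0$ for $i=1,2,3$. Let $P_j$ be the $L^2$-orthogonal projection onto $E_j$.

\begin{lemma}\label{pos}
For small $\eps$ and large $j$, we have $\cQ_j(f)\simeq\|f\|_E^2$ on $E_j$.
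\end{lemma}

\begin{proof}
The bound $|\cQ_j(f)|\lesssim\|f\|_E^2$ holds for all $f$, by \eqref{step} and \eqref{zdot}. By Duhamel's formula,
\[
\big(z(t_{j+1}),if\big)=\sum_n\sin(\delta_jn)|f_n|^2-\eps\int_{t_j}^{t_{j+1}}\big(\cV(t)z,S(t-t_{j+1})f\big)\,dt .
\]
By \eqref{duh}, replacing $z$ by $S(t-t_j)f$ costs at most $C_0\eps^2\|f\|_\rho^2$. Modulo $2\pi$, both $t-t_j$ and $t-t_{j+1}$ equal $\theta(t)+O(N^{-3/2})$. Replacing them by $\theta(t)$ changes $S(\cdot)f$ in $LS$ by $O(N^{-3/2})\|S\cN f\|_{LS}$, which is $o(1)\|f\|_E$ by \eqref{wts}. By \eqref{va} we may also replace $\cV$ by $\cV_0$, and $dt$ by $d\theta$.

Using \eqref{zdot} and $\sin x+x^2\ge x+\frac12x^2$ for $x\ge0$, we obtain
\[
\cQ_j(f)\ge2\pi\eps\,\mathfrak q_N(f)+\tfrac12\delta_j^2\|\cN f\|_{L^2}^2-C_0\eps^2\|f\|_\rho^2-o(1)\|f\|_E^2 .
\]
On $E_j$ we have $|\la f,\xi_i\ra|\le(C_0\eps+o(1))\|f\|_\rho$. Lemma \ref{disc} concludes the proof.
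\end{proof}

\begin{proof}[Proof of Proposition \ref{poly}]
\textbf{Step 1: The transverse part.}
We claim that
\begin{equation}\label{red}
\cQ_j\big(P_j\Phi(t_j,t_{j+1})f\big)\le(1+C/j)\,\cQ_{j+1}(f),\qquad f\in E_{j+1}.
\end{equation}
Let $\|f\|_E=1$ and $z(t)=\Phi(t,t_{j+1})f$. By \eqref{step} and \eqref{Y}, the real pairing of $Y_k$ with any solution of bounded $E$ norm changes by $O(1)$ between $t_j$ and $t_{j+1}$. So $(z,Y_k)(t_j)=O(1)$. The real-orthogonal projection of $z(t_j)$ onto the real span of the $Y_i(t_j)$ is therefore $\sum c_iY_i^*(t_j)$ with $c_i=O(1)$.

Let $\tilde z$ be the solution of \eqref{lin} equal to this projection at $t_j$. As the $T_i$ are approximate solutions,
\[
\tilde z(t_{j+1})=\textstyle\sum\tilde c_iY_i^*(t_{j+1})+O(j^{-\infty}),
\]
and the same argument gives $\tilde c_i=O(1)$. Conservation of the symplectic form gives $(z,iY_k)(t_j)=O(j^{-\infty})$. With \eqref{iso}, this shows that $(z-\tilde z)(t_j)=P_jz(t_j)+O(j^{-\infty})$.

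When $z$ is replaced by $z-\tilde z$, the first term of $\cQ_j$ changes by
\[
-\big(f,i\tilde z(t_j)\big)-\big(\tilde z(t_{j+1}),i(z-\tilde z)(t_j)\big).
\]
The first pairing would vanish if $Y_i^*(t_j)$ were replaced by $Y_i^*(t_{j+1})$. The second would be negligible after the opposite replacement. So both are $O(1/j)$ by \eqref{Y}. By \eqref{Y} and \eqref{zdot}, $\delta_j\|\dot{\tilde z}(t_j)\|_{L^2}\lesssim1/j$, so the second term of $\cQ_j$ also changes by $O(1/j)$. Now \eqref{red} follows from \eqref{incr} and Lemma \ref{pos}.

\smallskip\noindent\textbf{Step 2: The full flow.}
For $f\in\cH^2$, write $f=P_jf+\sum(a_k+i\tilde a_k)T_k(t_j)$ with $a,\tilde a\in\R^3$, and put $p_k=(f,iT_k(t_j))$. By \eqref{iso} and the invertibility of the matrix $(Y_i,Y_k^*)$, the norm
\[
\|f\|_{(j)}=|a|+j^L\cQ_j(P_jf)^{1/2}+j^{2L}|p|
\]
is equivalent to $\|f\|_{\cH^2}$ up to powers of $j$.

In the coordinates $(a,P_jf,p)$, the map $\Phi(t_j,t_{j+1})$ is block upper triangular up to $O(j^{-\infty})$. Indeed, up to such errors it maps $T_k(t_{j+1})$ to $T_k(t_j)$ and preserves $p$. Its diagonal blocks are the identity, the map in \eqref{red}, and the identity. By Lemma \ref{period}, the other blocks are $O(j^C)$ with $C$ independent of $L$. For $L\ge C+1$ we get
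\[
\|\Phi(t_j,t_{j+1})f\|_{(j)}\le(1+C'/j)\|f\|_{(j+1)} .
\]
Multiply these bounds, and use Lemma \ref{period} on the two end intervals.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
Put $\mathcal GF(t)=\int_t^\infty\Phi(t,t')(iF(t'))\,dt'$. Then $v=v_a+z$ solves \eqref{v} if
\begin{equation}\label{fix}
z=\eps\,\mathcal G\big(e^{-i\gamma}R+\mathcal C(v_a,z)\big).
\end{equation}
Let $\mathcal Y^{k,L}$ be the space with norm $\sup_{t\ge T}t^L\sum_{l\le k}\|\partial_t^lz\|_{\cH^2}$. Taking difference quotients shows that $\partial_t\mathcal GF=\mathcal G(\dot F+\eps\dot\cV\mathcal GF)$ when $F$ decays fast enough. All time derivatives of $v_a$ grow polynomially in the algebra $\cH^2$. So Proposition \ref{poly} gives $\mathcal G:\mathcal Y^{k,L}\to\mathcal Y^{k,L-C_k}$ for large $L$, with $C_k$ independent of $L$.

Since $R$ is negligible and $\mathcal C$ is at least quadratic in $z$, \eqref{fix} is a contraction on the unit ball of $\mathcal Y^{k,L}$ for $L\ge L_k$ and $T\ge T_{k,L}$. By uniqueness, the fixed points coincide for large $t$. We obtain one solution $v$ with
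\[
\|\partial_t^k(v-v_a)\|_{\cH^2}=O(t^{-\infty})\qquad\text{for every }k .
\]

We claim that, for integers $k,l\ge0$ with $k+l\ge1$ and for large $t$,
\begin{equation}\label{up}
\|\partial_t^kv\|_{\cH^l}\lesssim N^{k+\frac{l-1}2}.
\end{equation}
For $l=0,1$ this follows from Lemma \ref{calc}(2). Suppose it holds up to $l+1$. The Leibniz rule and $\cH^1\subset L^6$ give $\|\partial_t^k((W+|v|^2)v)\|_{\cH^l}\lesssim N^{k+l/2}$. Solving \eqref{v} for $\cN v$ then gives \eqref{up} for $l+2$. By the global theory recalled in the introduction, $v$ extends to an element of $C^\infty(\R,\mathcal S(\R^3))$.

By Lemma \ref{calc}(2) and $\gamma\to0$, the difference $v-Q-G(N(t),\theta(t))$ tends to zero in $\cH^1$. By \eqref{up} it is $O(N^{(l-1)/2})$ in every $\cH^l$, $l\ge1$. By interpolation it is $o(N^{(s-1)/2})$ in $\cH^s$ for every $s\ge1$. On the other hand, for $s\ge0$,
\[
\|G\|_{\cH^s}^2=\sum_n(4\omega_n)^sg_n^2=\Big(2\pi^2A\,4^s\int_0^\infty y^{s+\frac12}\varphi^2\,dy+o(1)\Big)N^{s-1}.
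\]
Return to $u(t)=\sqrt\kappa\,e^{-3it}v(4t)$ and put $Q_\kappa=\sqrt\kappa\,Q$. Then (1) and (2) follow from the last formula and \eqref{Nt}. Finally, $\limsup_{t\to+\infty}\|v(t)\|_{\cH^1}$ is bounded independently of $\kappa$. Conservation of mass and energy gives (3). \qed

\end{document}
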